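\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\let\p=\partial
\renewcommand{\O}{\Omega}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bO}{\overline{\Omega}}
\newcommand{\bx}{\bar x}
\newcommand{\bv}{\bar v}
\newcommand{\bz}{\bar z}
\newcommand{\ud}{\underline d}
\newcommand{\uv}{\underline v}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fN}{\mathfrak N}
\newcommand{\bk}{\mathbf k}
\newcommand{\Qg}{Q_{\mathrm{gain}}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

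\begin{document}
\title[Sharp H\"older regularity]{Sharp H\"older regularity of the Boltzmann equation past one or many convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cutoff Boltzmann equation with specular reflection outside uniformly convex obstacles. For one obstacle and hard spheres, An and Lee proved a short-time $C^{1/2}$ estimate with a weight that blows up at small velocities near the boundary. We remove the weight. For every potential $-3<\gamma\le1$, a solution with Lipschitz data is uniformly $C^{1/2}$ as long as it has a Gaussian upper bound. For finitely or infinitely many obstacles and $-1<\gamma\le1$, we prove local $C^{2^{-k}}$ regularity, where $k$ is the number of tangencies of the backward trajectory, and we show that the macroscopic fields are locally Lipschitz in the interior. Solutions with smooth data show that all these H\"older exponents are attained.
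\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns nonnegative solutions of the Boltzmann equation
\[
\p_tF+v\cdot\nabla_xF=\Qg(F,F)-\nu(F)F,\qquad F|_{t=0}=F_0,\qquad x\in\O,\ v\in\R^3,
\]
where
\[
\Qg(F_1,F_2)(v)=\iint_{\R^3\times\S^2}B\,F_1(u')F_2(v')\,d\omega du,\qquad
\nu(F)(v)=\iint_{\R^3\times\S^2}B\,F(u)\,d\omega du,
\]
$u'=u+((v-u)\cdot\omega)\omega$ and $v'=v-((v-u)\cdot\omega)\omega$. The kernel satisfies Grad's cutoff assumption
\[
B=|v-u|^\gamma q\Big(\frac{v-u}{|v-u|}\cdot\omega\Big),\qquad 0\le q(s)\le C_q|s|,\qquad -3<\gamma\le1 .
\]
Hard spheres correspond to $\gamma=1$ and $q(s)=|s|$.

\begin{definition}\label{def:domain}
Let $\O=\R^3\setminus\bigcup_i\overline{\cO_i}$, where the obstacles $\cO_i$ form a finite or countable family of bounded convex open sets with $C^2$ boundaries. We assume that all principal curvatures lie in a fixed interval $[1/R_0,1/r_0]\subset(0,\infty)$, and that distinct obstacles are at distance at least $\ell_0\in(0,1]$. We write $n$ for the unit normal pointing into $\O$, and $d(x)=\dist(x,\p\O)$.
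\end{definition}

By Blaschke's rolling theorem, each $y\in\p\cO_i$ has an inner and an outer tangent ball,
$\BB(y-r_0n(y),r_0)\subset\cO_i\subset\BB(y-R_0n(y),R_0)$. Hence, for $y,\bar y\in\p\cO_i$,
\begin{equation}\label{convex}
(\bar y-y)\cdot n(\bar y)\ge\frac{|y-\bar y|^2}{2R_0},\qquad |n(y)-n(\bar y)|\le\frac{|y-\bar y|}{r_0}.
\end{equation}

The boundary condition is $F(t,y,v)=F(t,y,R_yv)$ on $\p\O$, with $R_yv=v-2(v\cdot n(y))n(y)$. For $z=(x,v)\in\bO\times\R^3$, let $z_s=(X_s,V_s)$, $s\ge0$, be the backward billiard trajectory from $z$. Thus $\dot X_s=-V_s$, and $V_s$ is right continuous and changes only by specular reflections. A \emph{tangency} is a time at which $X_s\in\p\O$ and $V_s\cdot n(X_s)=0$. A \emph{mild solution} on $[0,T]$ is a Borel function which satisfies, at every point,
\begin{equation}\label{mild}
\begin{split}
F(t,z)&=e^{-\int_0^t\nu(F)(t-s,z_s)ds}F_0(z_t)\\
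&\quad+\int_0^te^{-\int_0^s\nu(F)(t-s',z_{s'})ds'}\Qg(F,F)(t-s,z_s)\,ds .
\end{split}
\end{equation}
For local existence see \cite{GKTT,AL}. Our estimates apply to any given solution.

\subsection{Historical background}
In strictly convex domains, Guo \cite{Guo} proved continuity away from the grazing set. Guo, Kim, Tonon and Trescases \cite{GKTT} obtained weighted $C^1$ estimates there by means of a kinetic distance. In non-convex domains, diffuse, inflow and bounce-back conditions create discontinuities \cite{Kim}, and BV estimates for diffuse reflection are given in \cite{BV}.

Specular reflection behaves differently. Outside one uniformly convex obstacle, Kim and Lee \cite{KL} proved $C^\beta$ regularity for every $\beta<\frac12$ by averaging the grazing singularity in velocity. An and Lee \cite{AL} reached $\beta=\frac12$ by also integrating this average along the trajectory. Both papers treat hard spheres on a short time interval. For $f=e^{|v|^2/4}F$, the main theorem of \cite{AL} reads
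\begin{equation}\label{AL}
\begin{gathered}
|f(t,z)-f(t,\bz)|\le C\,W\jp{v}e^{\varpi\jp{v}^2t}|z-\bz|^{1/2},\\
W=1+|v|^{-\delta}\mathbf 1_{\{d(x)\le\epsilon\}}+|\bv|^{-\delta}\mathbf 1_{\{d(\bx)\le\epsilon\}},
\end{gathered}
\end{equation}
with $0<\delta,\epsilon<1$ and a large $\varpi$. It gives no $C^{1/2}$ bound near $\{x\in\p\O,\ v=0\}$. Optimality is inferred there from the regularity of the trajectories. The same authors proved a weighted $C^{\frac14-}$ estimate between two concentric cylinders \cite{AL2}. We know of no earlier regularity result outside several obstacles, where the characteristics form a dispersing billiard \cite{Sinai,CM}.

\subsection{Main Theorems}
We write $\jp{v}=\sqrt{1+|v|^2}$, $\hat v=v/|v|$ (with $\hat 0=0$), $\uv=\min\{1,|v|\}$ and $\ud=\min\{1,d\}$. For $z=(x,v)$ and $\bz=(\bx,\bv)$ we set
\[
\delta(z,\bz)=|x-\bx|+\frac{|v-\bv|}{\jp{v}} .
\]
Our hypotheses are the following, with $0<b<a$ and an arbitrary $T<\infty$.
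\begin{itemize}
\item[(H1)] $F$ is a mild solution on $[0,T]$, and $0\le F\le Me^{-a|v|^2}$.
\item[(H2)] $F_0$ satisfies the boundary condition, and $|F_0(z)-F_0(\bz)|\le Ae^{-b|v|^2}\delta(z,\bz)$ whenever $|v-\bv|\le1$.
\end{itemize}
Constants in $\lesssim$ and $\sim$ may depend on $\O,\gamma,C_q,M,a,b,T$ and on the parameters $\varpi,b'$ below, but not on $A$.

\begin{definition}\label{def:alpha}
Suppose that there is one obstacle $\cO$. Let $t_*$ be the first time $s\ge0$ at which $\dist(x-sv,\cO)$ is minimal. Let $m$ be this minimum, $y\in\p\cO$ the point realizing it, and $\psi=|\hat v\cdot n(y)|$. We define
\[
\alpha(z)=\min\{1,\ |v|^2,\ m+\psi^2\}.
\]
\end{definition}

Thus $\alpha(z)=0$ exactly when $v=0$ or the backward trajectory has a tangency.

\begin{theorem}[One obstacle]\label{thm:one}
Suppose that there is one obstacle and $-3<\gamma\le1$. Assume \textup{(H1)} and \textup{(H2)}, and let $\varpi>0$. For $0\le t\le T$ and $z,\bz\in\bO\times\R^3$ with $|v-\bv|\le1$,
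\[
|F(t,z)-F(t,\bz)|\lesssim(1+A)e^{-(b-\varpi t)|v|^2}\frac{\delta(z,\bz)}{\sqrt{\alpha(z)+\delta(z,\bz)}} .
\]
In particular, $|F(t,z)-F(t,\bz)|\lesssim(1+A)e^{-(b-\varpi t)|v|^2}|z-\bz|^{1/2}$.
\end{theorem}

\begin{remark}
The data and solutions in \cite{AL} satisfy our hypotheses with $b=\frac14<a$. Theorem \ref{thm:one} then gives
\[
|f(t,z)-f(t,\bz)|\le Ce^{\varpi|v|^2t}|z-\bz|^{1/2},\qquad |z-\bz|\le1 .
\]
Compared with \eqref{AL}, the factors $W$ and $\jp v$ are gone, $\varpi$ is arbitrarily small, and $T$ need not be small. The solution is also locally Lipschitz where $\alpha>0$.
\end{remark}

\begin{theorem}[Many obstacles]\label{thm:many}
Let $\O$ be as in Definition \ref{def:domain} and $-1<\gamma\le1$. Assume \textup{(H1)} and \textup{(H2)}, and let $0\le t\le T$.

\noindent(1) For $x,\bx\in\bO$,
\[
\int_{\R^3}\jp{u}^2|F(t,x,u)-F(t,\bx,u)|\,du\lesssim(1+A)\frac{|x-\bx|}{\sqrt{\ud(x)+|x-\bx|}} .
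\]
So the mass, momentum and energy densities are locally Lipschitz in $\O$ and $C^{1/2}$ in $\bO$.

\noindent(2) If $v\ne0$ and the backward trajectory from $z$ has $k$ tangencies in $[0,t]$, then $F(t,\cdot)$ is H\"older continuous with exponent $2^{-k}$ in a neighborhood of $z$. Near points with $v=0$ it is $C^{1/2}$.

\noindent(3) Suppose that there are finitely many obstacles and that they satisfy the no-eclipse condition \cite{Ikawa}: $\overline{\cO_j}$ does not meet the convex hull of $\overline{\cO_i}\cup\overline{\cO_l}$ for $j\notin\{i,l\}$. This is automatic for two obstacles. Then, for $b'<b$ and $|v-\bv|\le1$,
\[
|F(t,z)-F(t,\bz)|\lesssim(1+A)e^{-b'|v|^2}|z-\bz|^{1/4}.
\]
\end{theorem}

\begin{theorem}[Optimality]\label{thm:sharp}
Let $\O$ and $B$ be as in Theorem \ref{thm:one} or Theorem \ref{thm:many}. Suppose that a segment in $\bO$ with endpoints in $\O$ meets $\p\O$ exactly at $y_1,\dots,y_k$, in this order, where $k\ge1$ and $n(y_j)\cdot n(y_{j+1})<0$ for $1\le j<k$. For every $T>0$ there is a solution satisfying \textup{(H1)}, with $F_0\in C_c^\infty(\O\times\R^3)$, such that $F(T,\cdot)$ is not locally H\"older continuous with any exponent larger than $2^{-k}$.

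Such a segment exists with $k=1$ for every obstacle, and with $k=2$ in the setting of Theorem \ref{thm:many}-(3) if there are at least two obstacles.
\end{theorem}

\begin{remark}
The optimal exponent is therefore $\frac12$ for one obstacle and $\frac14$ for two. Outside the unit balls centered at $(3j,(-1)^j,0)$, $j\in\mathbb Z$, every $k$ occurs, so no single H\"older exponent works for all smooth data. Periodic configurations, that is, tori with convex holes, are covered by Theorem \ref{thm:many}. We do not treat obstacles with vanishing curvature, boundaries with focusing parts, or several obstacles with $\gamma\le-1$.
\end{remark}

\subsection{Proof Sketch}
As in \cite{KL,AL}, we compare the mild formulations along two trajectories and average the grazing singularity in velocity and time. No estimate from these papers is used.

\textbf{(Step 1: One reflection)} A single convexity inequality, \eqref{basic}, controls two neighboring trajectories. The deflection caused by a grazing reflection is proportional to the speed. This factor compensates for the long time that a slow particle spends near the boundary, and it is the reason why $W$ can be removed.

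\textbf{(Step 2: One obstacle)} The function $\alpha$ plays the role of the kinetic distance of \cite{Guo,GKTT}. We express it through the distance from $v$ to the boundary of a convex cone. An interpolation in the manner of Hedberg \cite{Hedberg} then shows that the collision kernel lowers the order of the singularity $\alpha^{-1/2}$, for every $\gamma>-3$.

\textbf{(Step 3: Many obstacles)} Repeated tangencies make the flow much less regular, but its derivative is bounded by the Jacobian of the map $u\mapsto X_s(x,u)$. This map is injective for each sequence of obstacles, and there are only exponentially many sequences. The area formula therefore bounds the velocity average of the derivative, whatever the number of tangencies. The monotonicity and the injectivity used here are classical for dispersing billiards \cite{Sinai,CM,BFK}, and the change of variables $u\mapsto X_s$ is familiar from the $L^2$--$L^\infty$ method \cite{Guo}. We include the proofs.

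\section{Preliminaries}

Replacing $F(t,x,v)$ by $F(t,x,-v)$ preserves the collision operator and the hypotheses, and reverses the characteristics. \emph{From now on $\dot X_s=V_s$, and $\alpha$ is computed from the ray $x+sv$.} A bar marks the quantities associated with $\bz$.

Subtracting the equations along $z_s$ and $\bz_s$ gives
\begin{equation}\label{duh}
\begin{split}
F(t,z)-F(t,\bz)&=e^{-\int_0^t\nu(F)(t-s,z_s)ds}\big(F_0(z_t)-F_0(\bz_t)\big)\\
&\quad+\int_0^te^{-\int_0^s\nu(F)(t-s',z_{s'})ds'}E(t-s;z_s,\bz_s)\,ds,
\end{split}
\end{equation}
where the exponentials are at most $1$ and
\[
E(t;z,\bz)=\Qg(F,F)(t,z)-\Qg(F,F)(t,\bz)-\big(\nu(F)(t,z)-\nu(F)(t,\bz)\big)F(t,\bz).
\]

Fix $a'\in(b,a)$ and $\varsigma\in[1,3)$ with $0<\gamma+\varsigma\le2$. We take $\varsigma=1$ if $\gamma>-1$. With $e=\widehat{u-v}$ and a small $c>0$, put
\[
\bk_0(v,u)=\big(|u-v|^{-\varsigma}+|u-v|^2\big)e^{-a'(v\cdot e)^2},\qquad
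\bk(v,u)=\frac{|u-v|^{-\varsigma}e^{-c|u-v|^2}}{1+|(u+v)\cdot e|},
\]
\[
\cD(t;z,\bz)=\int_{\R^3}\bk_0(v,u)\,|F(t,x,u)-F(t,\bx,u+\bv-v)|\,du .
\]
The next lemma is a variant of Grad's estimates \cite{Grad}.

\begin{lemma}\label{lem:coll}
(1) If $|v-\bv|\le1$, then $|E(t;z,\bz)|\lesssim\cD(t;z,\bz)$.

\noindent(2) If $||v|-|\bv||\le1$, then $|E(t;z,\bz)|+|F(t,z)-F(t,\bz)|\lesssim\jp{v}^{-1}e^{-b|v|^2}$.

\noindent(3) For $\beta$ in a compact subset of $(0,b]$ and $c$ small enough,
\[
\jp{u-v}\bk_0(v,u)e^{-\beta|u|^2}\lesssim e^{-\beta|v|^2}\bk(v,u).
\]
\end{lemma}

\begin{proof}
Let $\eta=v'-v$ and $\zeta=u'-v$. Then $\eta\perp\zeta$, $u-v=\eta+\zeta$ and $du\,d\omega=2|\eta|^{-2}d\zeta d\eta$. Hence
\[
|\Qg(F_1,F_2)(v)|\lesssim\int_{\R^3}\int_{\eta^\perp}(|\eta|^2+|\zeta|^2)^{\frac{\gamma-1}2}|F_1(v+\zeta)||F_2(v+\eta)|\frac{d\zeta d\eta}{|\eta|}.
\]
The measure here is the Dirac mass of $\eta\cdot\zeta$, which is symmetric in $\eta$ and $\zeta$. If one of the two functions is $O(e^{-a'|\cdot|^2})$, we may thus assume that it is the one integrated over the plane $v+\eta^\perp$. This plane is at distance $|v\cdot\hat\eta|$ from the origin. Also $(|\eta|^2+|\zeta|^2)^{(\gamma-1)/2}\le|\eta|^{1-\varsigma}|\zeta|^{\gamma+\varsigma-2}$, and the last exponent is in $(-2,0]$. So the other function is integrated against a kernel $\lesssim\bk_0$.

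The collision operator commutes with velocity translations. Take $F_1=F(t,x,\cdot)$ and $F_2=F(t,\bx,\cdot+\bv-v)$, which are both $O(e^{-a'|\cdot|^2})$. Then $E$ is the value at $v$ of
\[
\Qg(F_1-F_2,F_1)+\Qg(F_2,F_1-F_2)-\nu(F_1-F_2)F_2 .
\]
Since $|u-v|^\gamma e^{-a'|v|^2}\le\bk_0(v,u)$, we get (1).

Conservation of energy gives $\Qg(F,F)\lesssim\jp{v}e^{-a|v|^2}$. Also $\nu(F)\lesssim\jp v$. Since $b<a$, (2) follows. For (3), use $|u|^2-|v|^2=(u\cdot e)^2-(v\cdot e)^2$ and
\[
(a'-\beta)(v\cdot e)^2+\beta(u\cdot e)^2\gtrsim|u-v|^2+((u+v)\cdot e)^2 .\qedhere
\]
\end{proof}

We call (2) the \emph{trivial bound}. It handles all pairs with $|v-\bv|>1$ that occur below, since then $\delta(z,\bz)\ge\jp{v}^{-1}$. In particular (H2) extends to $||v|-|\bv||\le1$. Define
\[
\delta^*(z,\bz)=\min\Big\{\delta(z,\bz),\ \inf_{y\in\p\O}\Big(|x-y|+|\bx-y|+\frac{|R_yv-\bv|}{\jp v}\Big)\Big\}.
\]
Passing through $F_0(y,v)=F_0(y,R_yv)$, we obtain
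\begin{equation}\label{data}
|F_0(z)-F_0(\bz)|\lesssim(1+A)e^{-b|v|^2}\delta^*(z,\bz)\qquad\text{if }||v|-|\bv||\le1 .
\end{equation}

We use the weights
\[
w_t(v)=e^{Kt-(\beta-\varpi t)|v|^2},\qquad\Lambda(v)=K+\varpi|v|^2,\qquad w_{t-s}=w_te^{-\Lambda s}.
\]
Here $0<\beta\le b$, and we decrease $\varpi$ so that $\varpi T\le\beta/2$. The parameter $K\ge1$ is large, and $\Lambda\ge\jp v$. Until $K$ is fixed, no constant depends on it. Finally, we use the two moduli
\[
\fm(z,\delta)=\frac{\delta}{\sqrt{\alpha(z)+\delta}},\qquad
\fr(z,\bz)=\frac{|x-\bx|}{\sqrt{\ud(x)+|x-\bx|}}+\frac{|v-\bv|}{\jp v}.
\]

\section{Difference estimates of characteristics}

\subsection{One obstacle}
In this subsection there is a single obstacle. In the notation of Definition \ref{def:alpha}, let $n=n(y)$ and $p=-v\cdot n$, so that $|p|=|v|\psi$. The trajectory is reflected if and only if $p>0$, and then $m=0$ and the reflection occurs at time $t_*$. If $p<0$, then $t_*=0$. Put
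\[
\sigma_s=\min\{1,|s-t_*|\},\qquad\lambda_s=1+\jp vs .
\]

\begin{lemma}\label{lem:dist}
For $s\ge0$ we have $\alpha(z_s)\ge\alpha(z)$ and
\[
\ud(X_s)\gtrsim\alpha(z)\sigma_s+\min\{1,|v|^2|s-t_*|^2\}.
\]
For $s\ge t_*$ we also have $\alpha(z_s)\ge\min\{\uv^2,\ud(X_s)\}$.
\end{lemma}

\begin{proof}
We have $X_s=y+mn+(s-t_*)V_s$ and $(X_s-y)\cdot n=m+|p||s-t_*|$. The distance to the outer ball at $y$ gives
\[
\ud(X_s)\gtrsim\min\{1,\ m+|p||s-t_*|+|v|^2|s-t_*|^2\},
\]
and $m+|p|\ge\alpha(z)$. The function $\alpha(z_s)$ is constant for $s<t_*$. For $s\ge t_*$ the function $d(X_s)$ is convex and nondecreasing. So the quantities $m$ and $\psi$ for $z_s$ are $d(X_s)\ge m$ and $\hat V_s\cdot\nabla d(X_s)\ge\psi$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $0<\delta=\delta(z,\bz)\le\frac12$ and $\fm=\fm(z,\delta)$. There are $0\le t_1\le t_2\le\infty$, with $t_2\ge t_*$, and $p_1\ge0$ such that the following hold.

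\noindent\textup{(I)} For $s<t_1$, we have $|X_s-\bar X_s|\le\lambda_s\delta$ and $V_s-\bar V_s=v-\bv$.

\noindent\textup{(II)} For $t_1\le s<t_2$,
\begin{gather*}
|X_s-\bar X_s|+p_1(s-t_1)\lesssim\lambda_s\delta,\qquad|V_s-\bar V_s|\le|v-\bv|+2p_1,\\
\alpha(z)\lesssim\lambda_s\delta+p_1/\jp v,\qquad|v|(s-t_1)+d(X_s)+\delta^*(z_s,\bz_s)\lesssim\lambda_s\fm .
\end{gather*}

\noindent\textup{(III)} For $s\ge t_2$,
\[
|X_s-\bar X_s|\lesssim\lambda_s\delta+|v|(s-t_2)\lambda_s\fm,\qquad|V_s-\bar V_s|\lesssim\jp v\delta+|v|\lambda_s\fm .
\]
In particular $\delta^*(z_s,\bz_s)\lesssim\lambda_s^2\fm$ for all $s$, and the same bound holds for $\delta(z_s,\bz_s)$ outside \textup{(II)}.
\end{lemma}

\begin{proof}
If neither trajectory is reflected, take $t_1=t_2=\infty$. Otherwise let $t_1$ be the first time at which one of them is reflected, let $p_1$ be its normal speed, and let $t_2=\max\{t_*,\bar t_*\}$. Then (I) is clear. We write the proof when $z$ is reflected at $t_1$, so that $t_1=t_*$ and $p_1=p$. Since $\jp v\sim\jp{\bv}$, the estimates obtained are symmetric in $z$ and $\bz$ up to constants, and they cover the other case as well.

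Let $\tau=\bar t_*-t_1$ and $\delta'=\lambda_{t_1}\delta$. The point $\bx+t_1\bv=\bar y+\bar m\bar n-\tau\bv$ is within $\delta'$ of $y$. If $\tau>0$, then $\bar p\ge0$. If $\tau<0$, then $\bar p\le0$, because $\bz$ is not reflected before $t_1$. Taking the inner product with $\bar n$ and using \eqref{convex}, we obtain
\begin{equation}\label{basic}
\frac{|y-\bar y|^2}{2R_0}+\bar m+|\tau\bar p|\le\delta' .
\end{equation}

We claim that
\begin{equation}\label{comp}
\alpha(z)+\delta'\sim\alpha(\bz)+\delta',\qquad\text{and both are }\sim\delta'\text{ if }\bar p\le0 .
\end{equation}
If $|v|^2\le\delta$, both values of $\alpha$ are $O(\delta)$. Otherwise $|\hat v-\hat{\bv}|\lesssim\sqrt\delta$. By \eqref{basic}, the signed quantities $-\hat v\cdot n>0$ and $-\hat{\bv}\cdot\bar n$ then differ by $O(\sqrt{\delta'})$. Together with $m=0$ and $\bar m\le\delta'$, this proves \eqref{comp}.

Next,
\begin{equation}\label{yy}
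|y-\bar y|+|\tau\bv|\lesssim\delta'+\frac{\delta'}{\sqrt{\alpha(\bz)+\delta'}}\lesssim\lambda_{t_1}\fm .
\end{equation}
Indeed, $|y-\bar y|$ and $|\tau\bv|$ differ by at most $2\delta'$. If $\alpha(\bz)\lesssim\delta'$, we use $|y-\bar y|\lesssim\sqrt{\delta'}$. Otherwise $\bar p>0$ and $\bar m=0$, so $\bar\psi^2\ge\alpha(\bz)$, and \eqref{basic} gives $|\tau\bv|\le\delta'/\bar\psi$. The last inequality in \eqref{yy} follows from \eqref{comp}.

Let $t_1\le s<t_2$, so that $s-t_1\le\tau$. We have $|p-\bar p|\le|v-\bv|+\min\{|v|,|\bv|\}|n-\bar n|$. By \eqref{basic}, $|\tau\bv|\lesssim\delta'+\sqrt{\delta'}$ and $|n-\bar n|\lesssim\min\{1,\sqrt{\delta'}\}$. Hence
\[
p(s-t_1)\le\bar p\tau+|v-\bv|s+|\tau\bv||n-\bar n|\lesssim\lambda_s\delta .
\]
Since $X_s=x+sv+2p(s-t_1)n$, this also bounds $|X_s-\bar X_s|$. By \eqref{yy},
\[
|X_s-y|+|\bar X_s-y|+(|v|+|\bv|)(s-t_1)\lesssim\lambda_s\fm ,
\]
and $|R_yV_s-\bar V_s|=|v-\bv|$. Finally $\alpha(z)\le\uv\psi\lesssim p/\jp v$. This proves (II).

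For $s\ge t_2$ we have $V_s=v+2pn$ and $\bar V_s=\bv+2\bar p_+\bar n$. Thus
\[
|V_s-\bar V_s|\lesssim|v-\bv|+\min\{|v|,|\bv|\}|y-\bar y| .
\]
Now (III) follows from \eqref{yy} by integration from $t_2$.
\end{proof}

\subsection{Many obstacles}
Fix $0<\kappa\le\ell_0/4$. A \emph{passage} is a maximal subinterval of $[0,t]$ on which $d(X_s)<\kappa$. Each passage concerns one obstacle. By convexity, consecutive passages concern different obstacles, so there are at most $1+2|v|t/\ell_0$ of them. Let $\alpha_j$ be the value of $\alpha$ at the beginning of the $j$-th passage, computed for its obstacle alone, and put
\[
k_\kappa(t,z)=\#\{j:\alpha_j<\kappa\}.
\]

\begin{lemma}\label{lem:flow}
There is $C_\kappa$, depending only on $\O$ and $\kappa$, with the following property. Let $k=k_\kappa(t,z)$, $\delta=\delta(z,\bz)$ and $\Pi=e^{C_\kappa(1+\jp vt)}$. If $\Pi\delta^{2^{-k}}<\kappa$, then
\[
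\sup_{s\le t}\delta^*(z_s,\bz_s)+\int_0^t\fr(z_s,\bz_s)\,ds\le\Pi\,\delta^{2^{-k}} .
\]
\end{lemma}

\begin{proof}
If there is no passage, both trajectories are straight and the claim is clear. Otherwise cut $[0,t]$ at the ends of all passages but the last. This gives intervals $[s_{j-1},s_j]$, $1\le j\le J$. On each of them, $X_s$ stays at distance at least $\kappa$ from all obstacles but one. Let
\[
\delta_j=\delta(z_{s_j},\bz_{s_j})\ \ (j\ge1),\qquad\delta_0=\delta,\qquad\fm_j=\frac{\delta_{j-1}}{\sqrt{\alpha_j+\delta_{j-1}}},\qquad\mu_j=1+\jp v(s_j-s_{j-1}).
\]
As long as $C\mu_j^2\fm_j<\kappa$, the point $\bar X_s$ does not meet the other obstacles either, and Lemma \ref{lem:two} applies on the $j$-th interval. For $j<J$ we have $d(X_{s_j})=\kappa$, so $s_j$ is not in regime (II). Hence $\delta_j\le C\mu_j^2\fm_j$.

Always $\fm_j\le\sqrt{\delta_{j-1}}$, and $\fm_j\le\kappa^{-1/2}\delta_{j-1}$ if $\alpha_j\ge\kappa$. By induction,
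\[
C\mu_j^2\fm_j\le\delta^{2^{-k}}\prod_{i=1}^JC\kappa^{-1/2}\mu_i^2\le\Pi\,\delta^{2^{-k}}
\]
for a suitable $C_\kappa$. This justifies the induction and bounds $\delta^*$.

It remains to integrate $\fr$ over the $j$-th interval, where we measure time from $s_{j-1}$. By Lemma \ref{lem:two},
\[
|X_s-\bar X_s|\lesssim\mu_j\delta_{j-1}+|v|(s-t_*)_+\mu_j\fm_j .
\]
The function $r\mapsto r/\sqrt{\ud+r}$ is increasing and subadditive. So Lemma \ref{lem:dist} bounds the position part of $\fr$ by $C_\kappa(\mu_j\sigma_s^{-1/2}+\mu_j^2)\fm_j$. The velocity part is $\lesssim\mu_j\fm_j$, apart from the term $2p_1/\jp v$ in regime (II), whose integral is $\lesssim\mu_j\delta_{j-1}$. We sum over $j$ and enlarge $C_\kappa$.
\end{proof}

\subsection{Jacobi fields}
Call $(x,u)\in\O\times(\R^3\setminus\{0\})$ \emph{regular} if its trajectory has no tangency. We write $\ell=|u|s$ for the length travelled and define, away from reflection times,
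\[
\cJ(\ell)=s^{-3}|\det\nabla_uX_s|,\qquad G(L)=\int_0^L\frac{\cJ(\ell)}{\sqrt{\ud(X_{\ell/|u|})}}\,d\ell .
\]
Since $X_s(x,u)=X_1(x,su)$, these quantities depend on $u$ only through $\hat u$. We write $G(x,\hat u,L)$ when necessary.

\begin{lemma}\label{lem:jac}
Let $(x,u)$ be regular. Let $(\xi_s,\eta_s)$ be the derivative of $(X_s,V_s)$ in the direction $(\xi_0,\eta_0)$, and put $\zeta=|\xi_0|/\sqrt{\ud(x)}+|\eta_0|/\jp u$. Then $\cJ\ge1$, and for $0<s\le T$,
\[
|\xi_s|\lesssim(1+\ell)\cJ(\ell)\zeta,\qquad|\xi_s|+\frac{|\eta_s|}{\jp u}\lesssim(1+\ell)G(\ell+2)\zeta .
\]
\end{lemma}

\begin{proof}
Between reflections $\dot\xi=\eta$ and $\dot\eta=0$. Consider a reflection at $y$ with incoming velocity $V$ and normal speed $p=|u|\psi$. The reflection time has derivative $\xi^-\cdot n/p$, and $y$ has derivative $P\xi^-$, where $P\xi=\xi+(\xi\cdot n)V/p$. Let $S\ge0$ be the shape operator at $y$. Differentiating the reflection law gives
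\begin{equation}\label{jump}
\xi^+=R_y\xi^-,\qquad\eta^+=R_y(\eta^-+\Theta\xi^-),\qquad\Theta=2pP^{\mathsf T}SP\ge0,\qquad\|\Theta\|\lesssim\frac{|u|}\psi .
\end{equation}
So $|\xi|$ is continuous and $\xi\cdot\eta$ does not decrease at reflections. Hence $s\mapsto|\xi_s|$ is convex. Taking $\xi_0=0$, we see that all singular values of $Y_s=\nabla_uX_s$ are at least $s$. Thus $\cJ\ge1$ and $\|Y_s\|\le s\cJ$.

Fix any $s>0$. Let $(\xi^\circ,\eta^\circ)$ be the field with $\xi^\circ_0=\xi_0$ and $\xi^\circ_s=0$. By convexity, $|\xi^\circ|\le|\xi_0|$ on $[0,s]$. Let $s_0=\min\{s,c\sqrt{\ud(x)}/|u|\}$ with $c$ small. There is at most one reflection in $[0,s_0]$. If there is one, at distance $\ell_1\le c\sqrt{\ud(x)}$ from $x$, the inner ball gives $d(x)\le\ell_1\psi+\ell_1^2/(2r_0)$. So $\psi\gtrsim\sqrt{\ud(x)}$. One of the flights in $[0,s_0]$ lasts at least $s_0/2$, and on it $|\eta^\circ|\le4|\xi_0|/s_0$. By \eqref{jump},
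\[
|\eta^\circ_0|\lesssim\Big(\frac1s+\frac{|u|}{\sqrt{\ud(x)}}\Big)|\xi_0| .
\]
Since $\xi_s=Y_s(\eta_0-\eta_0^\circ)$, we obtain for every $s>0$
\begin{equation}\label{xi}
|\xi_s|\lesssim(1+\ell+\jp us)\cJ(\ell)\zeta .
\end{equation}
For $s\le T$ this is the first estimate.

Now let $s\le T$, $\ell'\in[\ell+1,\ell+2]$ and $s'=\ell'/|u|$. By convexity, $|\xi_s|\le|\xi_0|+(s/s')|\xi_{s'}|$, and $s/s'\lesssim\underline u$. Before the first reflection $\eta_s=\eta_0$. Every later flight has length at least $\ell_0$, so on such a flight
\[
|\eta_s|\lesssim|u|\max_{[0,s']}|\xi|\le|u|(|\xi_0|+|\xi_{s'}|).
\]
By \eqref{xi}, $\underline u|\xi_{s'}|\lesssim(1+\ell)\cJ(\ell')\zeta$. Averaging over $\ell'$ gives the second estimate.
\end{proof}

\section{Singular regime integration}

We use the following consequence of the coarea formula. If $\cC$ is convex, the level sets of its signed distance function are convex surfaces, whose area in a ball of radius $r$ is at most $4\pi r^2$. Hence
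\begin{equation}\label{layer}
|\{u\in\BB(v,r):\dist(u,\p\cC)\le s\}|\le8\pi r^2s .
\end{equation}

\subsection{One obstacle}
For $x\in\bO$, let $\cC_x$ be the closed convex cone generated by $\cO-x$. For $v\neq0$ put $\Delta(v)=\dist(\hat v,\p\cC_x)$, and let $D=d(x)+\sqrt{d(x)}$.

\begin{lemma}\label{lem:cone}
We have $\min\{1,m+\psi^2\}\sim\min\{1,\Delta(\Delta+D)\}$.
\end{lemma}

\begin{proof}
Replace $\cO$ by its inner or outer ball at the point $y$ of Definition \ref{def:alpha}. This changes neither $m$ nor $\psi$. The three cones are nested, and $\hat v$ lies either in the interior of all of them or in the interior of none. So $\Delta$ and $d$ lie between their values for the two balls. For the ball of radius $R$,
\[
d(d+2R)=2R(x-y)\cdot n+|x-y|^2,\qquad(x-y)\cdot n\ge0 .
\]
The two values of $d$ are thus comparable, and it suffices to treat a ball.

Let $\phi$ be the angle between $v$ and the direction from $x$ to the center. Let $\phi_g\in(0,\frac\pi2]$ satisfy $\sin\phi_g=R/(R+d)$. Then $\Delta\sim|\phi-\phi_g|$ and $\frac\pi2-\phi_g\sim\sqrt{\ud}$.

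If $\phi\ge\frac\pi2$, then $m=d$, $\psi=|\cos\phi|$ and $\Delta\sim\psi+\sqrt{\ud}$, which gives the claim. If $\phi<\frac\pi2$, then
\[
R^2\psi^2+m(2R+m)=\big|(R+d)^2\sin^2\phi-R^2\big|=(R+d)^2|\sin(\phi-\phi_g)|\sin(\phi+\phi_g).
\]
For $d\le1$, we have $\sin(\phi+\phi_g)\sim\Delta+\sqrt d$. For $d\ge1$, we have $\sin(\phi+\phi_g)\sim\Delta+1/d$, so the right side is $\sim d\Delta(d\Delta+1)$. The claim follows in both cases.
\end{proof}

\begin{lemma}\label{lem:int}
Let $\epsilon=(3-\varsigma)/32$ and $0<\delta\le1$. Then
\[
\int_{\R^3}\frac{\bk(v,u)\,du}{\sqrt{\alpha(x,u)+\delta}}\lesssim\jp v^{8\epsilon}(\ud(x)+\delta)^{-\epsilon}(\alpha(x,v)+\delta)^{-\frac12+4\epsilon}.
\]
\end{lemma}

\begin{proof}
Write $\Xi(u)=(\alpha(x,u)+\delta)^{-1/2}$ and $g(s)=(\min\{1,s(s+D)\}+\delta)^{-1/2}$. By Lemma \ref{lem:cone},
\[
\Xi(u)\sim g(\Delta(u))+(\underline u^2+\delta)^{-1/2}.
\]
For $0<s\le\rho\le1$ we have
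\[
\frac{g(s)}{g(\rho)}\le\frac\rho s,\qquad\frac{g(s)}{g(\rho)}\lesssim\min\Big\{\delta^{-1/2},\Big(\frac\rho s\Big)^{1/2}\ud^{-1/2}\Big\}\lesssim\Big(\frac\rho s\Big)^{1/2}(\ud+\delta)^{-1/2}.
\]
A geometric mean gives $g(s)\lesssim g(\rho)(\rho/s)^{1-\epsilon}(\ud+\delta)^{-\epsilon}$.

Fix $r>0$ and let $\rho=r/(|v|+r)$. On $\BB(v,r)$ we have $\Delta(u)\ge\dist(u,\p\cC_x)/(|v|+r)$. By \eqref{layer},
\[
\fint_{\BB(v,r)}g(\Delta(u))\,du\lesssim\fint_0^\rho g(s)\,ds\lesssim(\ud+\delta)^{-\epsilon}g(\rho),\qquad g(\rho)\le\frac1\rho .
\]
If $v=0$ or $\rho\ge\Delta(v)/4$, then $g(\rho)\lesssim\Xi(v)$. If $\rho<\Delta(v)/4$, then $\Delta(u)\ge\Delta(v)/2$ on the ball, so the average is $\lesssim\Xi(v)$ directly. The average of $(\underline u^2+\delta)^{-1/2}$ is $\lesssim\min\{\Xi(v),1+1/r\}$. Therefore
\[
\fint_{\BB(v,r)}\Xi\lesssim(\ud+\delta)^{-\epsilon}\min\Big\{\Xi(v),1+\frac{\jp v}r\Big\}\le(\ud+\delta)^{-\epsilon}\,\Xi(v)^{1-8\epsilon}\Big(1+\frac{\jp v}r\Big)^{8\epsilon}.
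\]
Multiply by $r^{3-\varsigma}e^{-cr^2/4}$ and sum over dyadic $r$. The sum converges because $8\epsilon<3-\varsigma$.
\end{proof}

\subsection{Many obstacles}
In this subsection $\varsigma=1$. For $H\ge0$ on $\S^2$ let
\[
\|H\|_*=\sup_{\omega_0\in\S^2}\int_{\S^2}H(\omega)\log\frac4{|\omega-\omega_0|}\,d\omega .
\]
The denominator of $\bk$ satisfies
\[
|u-v|\big(1+|(u+v)\cdot e|\big)=|u-v|+\big||u|^2-|v|^2\big|\ge\tfrac12(|u|+|v|)\big(|\hat u-\hat v|+||u|-|v||\big),
\]
where $\hat v$ may be replaced by any unit vector if $v=0$. Integrating first in $|u|$, we get
\begin{equation}\label{ang}
\int_{\R^3}\bk(v,u)\frac{H(\hat u)}{|u|}\,du\lesssim\|H\|_* .
\end{equation}
We also note that $\bk(v,u)\le3\bk(v+h,u+h)$ for $|h|\le1$.

\begin{lemma}\label{lem:null}
For $x\in\O$, the point $(x,u)$ is regular for almost every $u$. Moreover, let $x_\theta$, $0<\theta<1$, be a piecewise linear path in $\O$, and let $h\in\R^3$ and $t\geq0$. For almost every $u$, and for all but countably many $\theta$, the point $(x_\theta,u+\theta h)$ is regular and $t$ is not one of its reflection times.
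\end{lemma}

\begin{proof}
Consider a trajectory whose first tangency is at time $s$, with an obstacle $\cO_i$. For nearby $(\theta,u)$, the preceding reflections are transversal. So the line carrying the next flight is a $C^1$ function of $(\theta,u)$ on each linear piece of the path. The minimum along this line of the signed distance to $\cO_i$ is also $C^1$. Its $u$-gradient is $Y_s^{\mathsf T}n$, which is nonzero because $Y_s$ is invertible. Likewise a reflection time has nonzero $u$-gradient, by homogeneity.

Apart from $u+\theta h=0$ and the corners of the path, the exceptional $(\theta,u)$ therefore lie in countably many $C^1$ hypersurfaces of $\R^4$. Their sections at fixed $\theta$ are null sets. By Sard's theorem for the projection $(\theta,u)\mapsto u$, almost every line parallel to the $\theta$-axis meets each hypersurface in a countable set.
\end{proof}

\begin{lemma}\label{lem:area}
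Uniformly in $x\in\O$ and $L>0$, we have $\|G(x,\cdot,L)\|_*\lesssim L^{3/14}e^{CL}$.
\end{lemma}

\begin{proof}
\textbf{(Step 1)} We show that each $y\in\O$ has at most $e^{C(1+L)}$ regular preimages under $u\mapsto X_1(x,u)$ with $|u|\le L$.

Cut a trajectory into pieces of length $\ell_0/8$. For each piece, record the cube of a grid of side $\ell_0/8$ in which it starts, and whether it contains a reflection. This record determines the sequence of obstacles that are hit, and there are at most $e^{C(1+L)}$ records.

Consider two trajectories from $x$ to $y$ with the same sequence. Denote their vertices by $y_j,\bar y_j$, $0\le j\le k+1$, and the lengths and unit directions of their flights by $l_j,\bar l_j$ and $e_j,\bar e_j$. Then $e_j-e_{j-1}=2\psi_jn(y_j)$. Summation by parts and \eqref{convex} give
\begin{align*}
\sum_{j=0}^k(l_j+\bar l_j)(1-e_j\cdot\bar e_j)&=\sum_{j=0}^k(e_j-\bar e_j)\cdot(l_je_j-\bar l_j\bar e_j)\\
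&=-2\sum_{j=1}^k\big(\psi_jn(y_j)-\bar\psi_jn(\bar y_j)\big)\cdot(y_j-\bar y_j)\le0 .
\end{align*}
So $e_j=\bar e_j$ for all $j$, and the trajectories coincide.

\textbf{(Step 2)} Let $\mathcal S\subset\S^2$ be a cap of radius $\rho\le2$. Let $\mathcal E$ be the set of points reached from $x$ with initial direction in $\mathcal S$ and length at most $L$. Since $du=\ell^2d\ell d\omega$ and $|X_1(x,u)-x|\le|u|$, the area formula and Step 1 give
\[
\int_{\mathcal S}G(x,\omega,L)\,d\omega\le e^{C(1+L)}\int_{\mathcal E}\frac{dy}{\sqrt{\ud(y)}\,|x-y|^2}\lesssim e^{CL}|\mathcal E|^{1/7}.
\]
The last step is H\"older's inequality with exponents $7$ and $\frac76$. Indeed, by \eqref{layer}, the integral of $\ud^{-7/12}$ over the part of $\O$ in a ball of radius $r\le1$ is $\lesssim r^{3-7/12}$, and $3-\frac7{12}-\frac73>0$.

Apply Lemma \ref{lem:flow} with $\kappa=\ell_0/4$ and $k_\kappa\le J:=C(1+L)$. It shows that $\mathcal E$ lies within $e^{C(1+L)}\rho^{2^{-J}}$ of a curve of length $L$. (If the smallness condition of that lemma fails, this is trivial after enlarging $C$.) Hence $|\mathcal E|\lesssim\min\{L^3,e^{CL}\rho^{2^{-J}}\}$, and
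\[
\int_{\mathcal S}G(x,\omega,L)\,d\omega\lesssim L^{3/14}e^{CL}\rho^{2^{-J}/14}.
\]
Summing over concentric caps with $\rho=2^{1-i}$, $i\ge0$, bounds $\|G\|_*$. The sum costs a factor $\lesssim2^J\lesssim e^{CL}$.
\end{proof}

\begin{lemma}\label{lem:avg}
Let $\beta<b$, $t\le T$, $h=\bv-v$, $|h|\le1$, and let $|x-\bx|$ be sufficiently small in terms of $\O$. Denote by $Z_s$ and $\bar Z_s$ the trajectories from $(x,u)$ and $(\bx,u+h)$. Then
\begin{align}
\int_{\R^3}\frac{\bk(v,u)}{\jp{u-v}}e^{\beta|u|^2}|F_0(Z_t)-F_0(\bar Z_t)|\,du&\lesssim_\beta(1+A)\fr(z,\bz),\label{avg1}\\
\int_{\R^3}\frac{\bk(v,u)}{\jp{u-v}}\int_0^te^{-\Lambda(u)s}\fr(Z_s,\bar Z_s)\,ds\,du&\le o(1)\,\fr(z,\bz),\label{avg2}
\end{align}
where $o(1)\to0$ as $K\to\infty$, uniformly in $t,z,\bz$.
\end{lemma}

\begin{proof}
\textbf{(Step 1)} We join $x$ to $\bx$ by a path $x_\theta$, $0\le\theta\le1$. Let $r=|x-\bx|$. If $d(x)\ge2r$, take the segment. Otherwise let $n=\nabla d(x)$ and take the polygon with vertices $x$, $x+2rn$, $\bx+2rn$, $\bx$. Here $d(x+sn)\ge s$ and $d(\bx+sn)\ge s/2$ for $s\le2r$, by convexity of the obstacle, and $d\ge r$ on the middle side. If $x=\bx\in\p\O$, we use instead the closed polygon with vertices $x$, $x+|h|^2\jp v^{-2}c\,n$, $x$, for a small $c$. Put
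\[
u_\theta=u+\theta h,\qquad\zeta_\theta=\frac{|\dot x_\theta|}{\sqrt{\ud(x_\theta)}}+\frac{|h|}{\jp v}.
\]
In all cases $\int_0^1\zeta_\theta\,d\theta\lesssim\fr(z,\bz)$. The quantity $\zeta$ of Lemma \ref{lem:jac} for the direction $(\dot x_\theta,h)$ at $(x_\theta,u_\theta)$ is $\lesssim\jp{u-v}\zeta_\theta$.

We use the mean value inequality in the following form. If a continuous map of an interval into a normed space has a finite pointwise Lipschitz constant outside a countable set, then its increment is at most the integral of that constant. By Lemmas \ref{lem:flow} and \ref{lem:null}, and by \eqref{data}, this applies for almost every $u$ to $F_0$ at time $t$, to the position at any time, and to the velocity viewed as an element of $L^1((0,t);e^{-\Lambda s}ds)$, as functions of $\theta$.

\textbf{(Step 2)} For a large fixed $C_0$, let $H_0(x,\omega)=\int_0^\infty e^{-C_0L}G(x,\omega,L)\,dL$. Then $\|H_0\|_*\lesssim1$ by Lemma \ref{lem:area}, and $G(L)\le e^{C_0(L+1)}H_0$ by monotonicity. By (H2), Lemma \ref{lem:jac} and $\beta<b$,
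\[
e^{\beta|u|^2}|F_0(Z_t)-F_0(\bar Z_t)|\lesssim_\beta(1+A)\jp{u-v}\int_0^1\frac{H_0(x_\theta,\hat u_\theta)}{|u_\theta|}\zeta_\theta\,d\theta .
\]
Now \eqref{ang}, after the translation $u\mapsto u_\theta$, gives \eqref{avg1}.

\textbf{(Step 3)} A curve from $X$ to $\bar X$ has length at least $|X-\bar X|$ in the ball $\BB(X,|X-\bar X|)$, where $\ud\le\ud(X)+|X-\bar X|$. Also, moving a reflection time $\tau_j$ changes the velocity in $L^1$ at the rate $2p_j|\p_\theta\tau_j|\le2|\xi_{\tau_j}|$. So the time integral in \eqref{avg2} is $\lesssim\int_0^1\mathcal R_\theta\,d\theta$, where, along the trajectory from $(x_\theta,u_\theta)$,
\[
\mathcal R_\theta=\int_0^te^{-\Lambda s}\Big(\frac{|\xi_s|}{\sqrt{\ud(X_s)}}+\frac{|\eta_s|}{\jp{u_\theta}}\Big)ds+\frac1{\jp{u_\theta}}\sum_{\tau_j\le t}e^{-\Lambda\tau_j}|\xi_{\tau_j}| .
\]
We have $\Lambda(u)\ge\Lambda_0\jp{u_\theta}$ with $\Lambda_0\to\infty$ as $K\to\infty$. By Lemma \ref{lem:jac} and the substitution $\ell=|u_\theta|s$, the integral in $\mathcal R_\theta$ is
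\[
\lesssim\frac\zeta{|u_\theta|}\int_0^\infty e^{-\Lambda_0\ell/2}\big(G'(\ell)+G(\ell+2)\big)d\ell .
\]
At the first reflection, $\ud(x_\theta)\le\jp{u_\theta}\tau_1$, so
\[
e^{-\Lambda\tau_1}|\xi_{\tau_1}|\le e^{-\Lambda\tau_1}\big(\sqrt{\jp{u_\theta}\tau_1}+\jp{u_\theta}\tau_1\big)\zeta\lesssim\Lambda_0^{-1/2}\zeta .
\]
For $j\ge2$, the length intervals $(|u_\theta|\tau_j-\ell_0,|u_\theta|\tau_j)$ are disjoint and lie in $(0,\infty)$. By Lemma \ref{lem:jac}, the sum over these $j$ is $\lesssim\zeta\int_0^\infty e^{-\Lambda_0\ell/2}G(\ell+3)d\ell$. Altogether $\mathcal R_\theta\lesssim\zeta|u_\theta|^{-1}H_1(x_\theta,\hat u_\theta)$, where
\[
H_1=\Lambda_0^{-1/2}+\int_0^\infty e^{-\Lambda_0\ell/2}\big(\Lambda_0G(\ell)+G(\ell+3)\big)d\ell .
\]
Lemma \ref{lem:area} gives $\|H_1\|_*\lesssim\Lambda_0^{-3/14}$ for large $\Lambda_0$. Then \eqref{ang} proves \eqref{avg2}.
\end{proof}

\section{Proof of the regularity theorems}

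Both proofs use a seminorm with an additive parameter $\iota>0$. This makes the seminorm finite for every solution satisfying (H1), so no approximation is needed.

\subsection{Proof of Theorem \ref{thm:one}}
Take $\beta=b$ and define
\[
\fN=\sup_{t\le T,\ |v-\bv|\le1}\frac{|F(t,z)-F(t,\bz)|}{w_t(v)\big(\fm(z,\delta(z,\bz))+\iota\big)}<\infty .
\]

\textbf{(Step 1)} The function $\fm(z,\cdot)$ is increasing, and $\fm(z,c\delta)\le c\,\fm(z,\delta)$ for $c\ge1$. Also $\delta((x,u),(\bx,u+\bv-v))\le2\jp{u-v}\delta(z,\bz)$. Hence Lemmas \ref{lem:coll} and \ref{lem:int} give, for $||v|-|\bv||\le1$ and any $\delta_1\ge\delta(z,\bz)$,
\begin{equation}\label{E1}
|E(t;z,\bz)|\lesssim w_t(v)\Big[(\fN+1)\frac{\jp v^{8\epsilon}\,\delta_1}{(\ud(x)+\delta_1)^{\epsilon}(\alpha(z)+\delta_1)^{\frac12-4\epsilon}}+\fN\iota\Big].
\end{equation}
When $|v-\bv|>1$ or $\delta_1>1$, this follows from the trivial bound.

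\textbf{(Step 2)} Fix $t,z,\bz$ with $|v-\bv|\le1$, and write $\delta=\delta(z,\bz)$, $\alpha=\alpha(z)$ and $\fm=\fm(z,\delta)$. By the trivial bound we may assume $0<\delta\le\frac12$. By \eqref{data} and Lemma \ref{lem:two}, the first term in \eqref{duh} is
\[
\lesssim(1+A)e^{-b|v|^2}\lambda_t^2\fm\lesssim(1+A)w_t(v)\fm .
\]
In the second term we apply \eqref{E1} at $(t-s;z_s,\bz_s)$, with $w_{t-s}=w_te^{-\Lambda s}$. The terms with $\iota$ contribute $\lesssim w_t(v)\fN\iota/K$. We estimate the rest in the three regimes of Lemma \ref{lem:two}. By Lemma \ref{lem:dist},
\begin{equation}\label{low}
\ud(X_s)+\delta\gtrsim(\uv^2+\delta)\sigma_s^2\ge(\alpha+\delta)\sigma_s^2 .
\end{equation}

In regime (I), take $\delta_1=2\lambda_s\delta$. By \eqref{low} and $\alpha(z_s)\ge\alpha$, the fraction in \eqref{E1} is $\lesssim\jp v^{8\epsilon}\lambda_s\fm\,\sigma_s^{-2\epsilon}$.

In regime (III), take $\delta_1=C\lambda_s^2(\delta+\uv\fm)$. Since $s\ge t_*$, Lemma \ref{lem:dist} also gives $\alpha(z_s)+\delta\gtrsim(\uv^2+\delta)\sigma_s^2$. The fraction is therefore
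\[
\lesssim\jp v^{8\epsilon}\lambda_s^2\,\frac{\delta+\uv\fm}{\sqrt{\uv^2+\delta}}\,\sigma_s^{-1+6\epsilon}\lesssim\jp v^{8\epsilon}\lambda_s^2\,\fm\,\sigma_s^{-1+6\epsilon}.
\]
Here the factor $\uv$ in the deflection cancels the singularity at $v=0$. Since $2\epsilon\le1-6\epsilon$ and $\jp v^2\lesssim\Lambda$, and
\[
\jp v^{8\epsilon}\int_0^\infty e^{-\Lambda s}\lambda_s^2\sigma_s^{-1+6\epsilon}ds\lesssim\jp v^{8\epsilon}\Lambda^{-6\epsilon}\lesssim K^{-2\epsilon},
\]
regimes (I) and (III) contribute $\lesssim w_t(v)(\fN+1)K^{-2\epsilon}\fm$.

\textbf{(Step 3)} Consider regime (II), and let $s^*=\min\{t_2,t_1+1/\Lambda\}$. Then $\int_{t_1}^{t_2}e^{-\Lambda s}ds\le e^{-\Lambda t_1}(s^*-t_1)$ and $e^{-\Lambda t_1}\lambda_{s^*}\lesssim1$. So Lemma \ref{lem:two} gives
\begin{equation}\label{mis}
|v|\int_{t_1}^{t_2}e^{-\Lambda s}ds\lesssim\fm,\qquad p_1\int_{t_1}^{t_2}e^{-\Lambda s}ds\lesssim\delta .
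\end{equation}
Fix a small $\alpha_0>0$.

Suppose that $\alpha+\delta\ge\alpha_0$. Then $|v|^2\ge\alpha_0/2$ or $\delta\ge\alpha_0/2$. In either case $\int_{t_1}^{t_2}e^{-\Lambda s}ds\lesssim\fm/\alpha_0$. By the trivial bound, regime (II) contributes $\lesssim w_t(v)\fm/\alpha_0$.

Suppose that $\alpha+\delta<\alpha_0$. We use \eqref{E1} with $\delta_1=C(\lambda_s\delta+p_1/\jp v)\gtrsim\alpha+\delta$. The fraction is $\lesssim\jp v^{8\epsilon}\delta_1(\alpha+\delta)^{-\frac12+3\epsilon}$. By \eqref{mis}, $\int_{t_1}^{t_2}e^{-\Lambda s}\delta_1ds\lesssim\delta/\jp v$. So regime (II) contributes $\lesssim w_t(v)(\fN+1)\alpha_0^{3\epsilon}\fm$.

\textbf{(Step 4)} We have proved
\[
\fN\le C(1+A+\alpha_0^{-1})+C(K^{-2\epsilon}+\alpha_0^{3\epsilon})(\fN+1).
\]
Fix $K$ large and $\alpha_0$ small. Then $\fN\lesssim1+A$, uniformly in $\iota$. Letting $\iota\to0$ proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:many}}
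Given $b'<b$, choose $\beta<b$ and $\varpi$ with $\beta-\varpi T>b'$. Define
\[
\fN=\sup_{t\le T,\ |v-\bv|\le1}\frac{\cD(t;z,\bz)}{w_t(v)\big(\fr(z,\bz)+\iota\big)} .
\]
Lemma \ref{lem:coll}-(3) gives $\cD\lesssim e^{-b|v|^2}$. So $\fN$ is finite, and pairs for which $|x-\bx|$ is not small contribute $O(1)$ to it. By Lemma \ref{lem:coll},
\begin{equation}\label{E2}
|E(t;z,\bz)|\lesssim w_t(v)\big((\fN+1)\fr(z,\bz)+\fN\iota\big)\qquad\text{if }||v|-|\bv||\le1 .
\end{equation}
Insert \eqref{E2} in \eqref{duh} for the pair $(x,u)$, $(\bx,u+\bv-v)$. Multiply by $\bk_0(v,u)$ and integrate in $u$. By Lemma \ref{lem:coll}-(3) and Lemma \ref{lem:avg},
\[
\fN\le C(1+A)+o(1)(\fN+1)\qquad(K\to\infty).
\]
Fix $K$ large and let $\iota\to0$. We obtain $\cD\lesssim(1+A)w_t(v)\fr$. With $v=\bv=0$, this is (1).

Now \eqref{duh}, \eqref{data}, \eqref{E2} and Lemma \ref{lem:flow} give, for $0<\kappa\le\ell_0/4$ and $|v-\bv|\le1$,
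\begin{equation}\label{kappa}
|F(t,z)-F(t,\bz)|+\int_0^t|E(t-s;z_s,\bz_s)|ds\lesssim_\kappa(1+A)e^{-b'|v|^2}\delta(z,\bz)^{2^{-k_\kappa(t,z)}} .
\end{equation}
The factor $\Pi$ is absorbed by the Gaussian. If the smallness condition of Lemma \ref{lem:flow} fails, the trivial bound gives \eqref{kappa}.

To prove (2), let $v\neq0$. The trajectory from $z$ meets $\p\O$ finitely many times in $[0,t]$. By Lemma \ref{lem:flow}, the flow is continuous with respect to $\delta^*$. If $\kappa$ is small and $z'$ is close to $z$, every passage of $z'$ therefore occurs near one of these contacts, and there is at most one near each. A passage near a transversal contact starts at a point where $d\le\kappa$ and $|\hat V\cdot\nabla d|\ge c>0$. By Lemma \ref{lem:dist}, this point is within $C\sqrt\kappa$ of the associated point $y$. Hence $\psi\ge c/2$, and the passage is not counted. So $k_\kappa(t,z')\le k$, and \eqref{kappa} applies. If $|v|T<\ell_0/2$, there is at most one passage, which gives the assertion near $v=0$.

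To prove (3), take $\kappa$ so small that $|v|^2<\kappa$ allows at most one passage. Suppose that a counted passage, near $\cO_j$, lies between passages near $\cO_i$ and $\cO_l$. Then $j\notin\{i,l\}$, and the trajectory is deflected at $\cO_j$ by an angle $O(\sqrt\kappa)$ or not at all. So $\cO_j$ is within $C\sqrt\kappa$ of the convex hull of $\cO_i\cup\cO_l$. This is impossible for small $\kappa$. Only the first and last passages can be counted, so $k_\kappa\le2$, and \eqref{kappa} gives (3). \qed

\section{Proof of the optimality theorem}

\textbf{(Step 1: Trajectories)} Write the segment as $X_s=x+sv$, $0\le s\le T$, with $X_{\tau_j}=y_j$, and let $n_j=n(y_j)$. Then $v\cdot n_j=0$. For small $h>0$ let $\bz=(x-hn_1,v)$ and $h_j=h^{2^{-j}}$.

Suppose that the flight of $\bar X$ approaching $y_j$ is $X_s+\chi(s)$, where $\chi$ is affine and
\begin{equation}\label{ind}
|\chi|+|\chi'|\lesssim h_{j-1}\ \text{ on }[0,T],\qquad\chi(\tau_j)\cdot n_j\le-ch_{j-1}.
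\end{equation}
This holds for $j=1$. By the inner ball condition, $y_j+\chi(\tau_j)$ lies in the obstacle at depth $\gtrsim h_{j-1}$. So the flight is reflected at some point $y'$, with normal speed $p'$. Let $\psi'=p'/|v+\chi'|$.

Since $(y_j-y')\cdot n_j\lesssim h_{j-1}=h_j^2$, \eqref{convex} gives $|y'-y_j|\lesssim h_j$. Hence $n(y')=n_j+O(h_j)$ and $\psi'\lesssim h_j$. On the other hand, the line cuts a chord of length $2R_0\psi'$ from the outer ball at $y'$, so its depth in the obstacle is at most $2R_0\psi'^2$. Thus $p'\sim\psi'\sim h_j$.

After the reflection,
\[
\chi(s)=2p'(s-\tau_j)n_j+O(h_j^2),\qquad\chi'=2p'n_j+O(h_j^2).
\]
Since $n_j\cdot n_{j+1}<0$, this gives \eqref{ind} for $j+1$. At the end we obtain
\begin{equation}\label{defl}
|z_T-\bz_T|\lesssim h_k,\qquad(\bar V_T-v)\cdot n_k\gtrsim h_k .
\end{equation}

\textbf{(Step 2: The solution)} Choose $0\le\tilde F_0\in C_c^\infty(\O\times\R^3)$ equal to $1+(v'-v)\cdot n_k$ for $(x',v')$ near $z_T$. Choose $M$ with $\tilde F_0\le\frac M2e^{-2|v'|^2}$. Consider the equation with kernel $\varepsilon B$, $0<\varepsilon\le1$. On the set of Borel functions
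\[
\{0\le\tilde F(t,x',v')\le Me^{-(2-t/T)|v'|^2}\},
\]
we have $\nu\lesssim\varepsilon\jp{v'}$ and $\Qg\lesssim\varepsilon\jp{v'}e^{-(2-t/T)|v'|^2}$. The same bounds hold for differences, multiplied by their weighted supremum norm. Moreover,
\[
\sup_{s\le T}\jp{v'}se^{-s|v'|^2/T}+\int_0^T\big(\jp{v'}+\jp{v'}^2s\big)e^{-s|v'|^2/T}ds\lesssim1 .
\]
So for small $\varepsilon$ the right side of \eqref{mild} is a contraction of this set into itself. Its fixed point $\tilde F$ satisfies (H1) and (H2) with $a=1$, $b=\frac12$, and with $M,A$ independent of $\varepsilon$.

\textbf{(Step 3: The lower bound)} Our estimates use only the upper bound on the kernel. So the seminorms $\fN$ of $\tilde F$ are bounded uniformly in $\varepsilon$, while every bound for $E$ gains a factor $\varepsilon$. By Steps 2 and 3 of the proof of Theorem \ref{thm:one}, or by \eqref{kappa} with $k_\kappa(T,z)\le k$,
\[
\int_0^T|E(T-s;z_s,\bz_s)|\,ds\le C\varepsilon h_k .
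\]
The damping factor in the first term of \eqref{duh} is at least $\frac12$ for small $\varepsilon$. By \eqref{defl},
\[
|\tilde F(T,z)-\tilde F(T,\bz)|\ge(c-C\varepsilon)h_k\ge\frac c2|z-\bz|^{2^{-k}}
\]
for a fixed small $\varepsilon$ and all small $h$. The function $F=\varepsilon\tilde F$ solves the equation with kernel $B$ and has the required properties.

\textbf{(Step 4: Existence of the segment)} For $k=1$, any short tangent segment works. For two obstacles $\cO_1,\cO_2$, the continuous function
\[
\S^2\ni e\longmapsto\min_{x\in\overline{\cO_2}}x\cdot e-\max_{x\in\overline{\cO_1}}x\cdot e
\]
is positive at the normal of a separating plane and negative at its opposite. At a zero $e$ we obtain a common tangent plane, with normals $e$ and $-e$ at the two contact points. Under the no-eclipse condition, the segment joining these points meets no other obstacle. A slight extension of it satisfies the hypothesis with $k=2$. \qed

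\end{document}
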